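# Compactness For Nahm Pole Solutions On Hyperbolic Three-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taubes showed that a sequence of $SU(2)$ Nahm pole solutions of the Kapustin-Witten equations on $Y\times\mathbb R_+$, with bounded Chern-Simons functional, either has a convergent subsequence or diverges along a weak $\mathbb Z/2$ harmonic one-form. He excluded the second alternative when $Y$ has positive Ricci curvature. We exclude it for every closed hyperbolic three-manifold, although many of these carry such forms. As a consequence, only finitely many instanton numbers occur. The proof uses a Weitzenbock formula whose weights depend on the Higgs field.

## 1 Introduction

Let $Y$ be a closed, connected, oriented three-manifold, with metric $g$, Ricci tensor $\mathrm{Ric}$ and scalar curvature $R$. The Kapustin-Witten equations [1] on $Y\times\mathbb R_+$, in the gauge $A_y=0$ and with $\phi_y=0$, are
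$$\partial_yA=\star\, d_A\phi,\qquad \partial_y\phi=\star(F_A-\phi\wedge\phi),\qquad d_A\star\phi=0.\tag{1.1}$$
Here $A$ is a $y$-dependent $SU(2)$ connection on $Y$, and $\phi$ is a one-form with values in the adjoint bundle. We normalize the metric on this bundle so that the bracket is the cross product.

The Nahm pole boundary condition involves an oriented isometry $e$ from $TY$ to the adjoint bundle, which we use to identify the two. With $\omega$ the Levi-Civita connection, it requires that
$$A-\omega=O(y^{3/4}),\qquad \phi-e/y=O(y^{3/4})\qquad(y\to0),\tag{1.2}$$
with the same bounds for first derivatives along $Y$. The condition is usually stated in a weaker form. The regularity theorem of Mazzeo and Witten [3] shows that the weaker form implies (1.2); see [4] for the expansions in the present gauge. We call a smooth solution of (1.1) and (1.2) a *Nahm pole solution*. Along such a solution, the function
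$$\mathrm{cs}(y)=\int_{Y\times\{y\}}\big(\langle\phi,\star F_A\rangle-\det\phi\big)$$
is nondecreasing. It is the imaginary part of the Chern-Simons functional of $A+i\phi$.

Witten proposed to obtain invariants by counting these solutions according to their instanton number [2], and this raises the question of compactness. Leung and Takahashi proved an energy bound for the round $S^3$ [5]. Taubes [6] proved, for any $Y$, that a sequence of solutions with $\mathrm{cs}$ bounded above has a convergent subsequence unless the $L^2$ norm $\|\phi(1)\|$ on $Y\times\{1\}$ diverges. In the divergent case, the normalized fields tend to a weak $\mathbb Z/2$ harmonic one-form. He ruled this out when $\mathrm{Ric}>0$.

Some hypothesis on $Y$ is necessary. He and Mazzeo [7] showed that for the product of a circle with a surface of genus at least two, the moduli space is the noncompact Hitchin section. For hyperbolic $Y$, the question has to our knowledge remained open. It cannot be answered by showing that the limiting forms do not exist, since they exist whenever $b_1(Y)>0$, and more generally whenever $Y$ is Haken [8].

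We prove two things. The first holds for every metric. Suppose that $\|\phi_n(1)\|\to\infty$ and that $\mathrm{cs}_n(1)/\|\phi_n(1)\|$ is bounded above. Then along a subsequence there is a nonzero limiting form $\nu$, and
$$\liminf_{n\to\infty}\frac{\mathrm{cs}_n(1)}{\|\phi_n(1)\|}\ \ge\ \Theta(\nu):=-\frac12\int_Y\left(\frac{|\nabla\nu|^2}{|\nu|}+R\,|\nu|\right).\tag{1.3}$$
The same integral appears in Stern's work on harmonic maps $u:Y\to S^1$ [9]. His inequality says that $\Theta(du)$ is at least $-2\pi$ times the average Euler characteristic of the level sets.

The second is that $\Theta(\nu)>0$ when the metric is hyperbolic, or $C^2$ close to hyperbolic. For such a metric, there are therefore constants $c_1,c_2>0$ such that every Nahm pole solution on $Y\times(0,1]$ obeys
$$\mathrm{cs}(1)\ \ge\ c_1\|\phi(1)\|-c_2.\tag{1.4}$$
So Taubes' divergent alternative never occurs. We also deduce that the solutions with a flat limit at $y=\infty$ have only finitely many instanton numbers. Precise statements are in section 4.

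The method comes from [3]. Mazzeo and Witten proved uniqueness on a half-space by rearranging the Weitzenbock formula so that each square vanishes on the Nahm pole solution. On a curved manifold, their formula acquires a term $\mathrm{Ric}(\phi,\phi)$. For hyperbolic $Y$ this term is negative and quadratic in $\phi$, whereas the effect in (1.3) is linear. We rearrange the formula once more, adapting it to all solutions of Nahm's equations on the half-line with a pole at the origin. The curvature term is then of linear size, and its competition with the positive terms can be computed. A related degeneration, of Fueter sections to $\mathbb Z/2$ harmonic forms, was studied by Esfahani and Li [11].

The bound (1.4) also bears on Mikhaylov's conjecture [10] that the endpoints of these flows form an integration cycle for Chern-Simons theory. It shows that the Morse function $-\mathrm{cs}$ is bounded above on that set and tends to $-\infty$ with $\|\phi\|$. We do not prove his sharper conjecture, which would imply that only one solution has a flat limit. Nor do we treat knots or other gauge groups.

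## 2 A Weitzenbock Formula For Large Fields

We first recall the formula of [3], and then describe the model solutions that govern large fields. These suggest a modified formula, whose positivity we prove at the end of the section. Repeated indices are summed in an orthonormal frame, and a prime denotes $\partial_y$. The letter $c$ denotes positive constants that do not depend on the solution.

### 2.1 The Formula Adapted To The Nahm Pole

Set
$$B=\star F_A,\quad E=\star d_A\phi,\quad C=\star(\phi\wedge\phi),\quad P=\phi',\quad \Delta=\det\phi,\quad X_{ij}=\nabla_i\phi_j,\quad h_{ij}=\langle\phi_i,\phi_j\rangle .$$
The equations say that $A'=E$, $P=B-C$ and $X_{ii}=0$. Since $C$ is the cofactor matrix of $\phi$, we have $\Delta'=\langle C,P\rangle$, $|C'|\le\sqrt2|\phi||P|$, and
$$\langle\phi_i,C_j\rangle=\Delta g_{ij},\qquad |C|\le\frac{|\phi|^2}{\sqrt3},\qquad |C|^2\ge3|\Delta|^{4/3},\qquad|\Delta||\phi|\le\frac{|C|^2}{\sqrt3}.\tag{2.1}$$

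For bundle-valued one-forms, define
$$\mathcal N(\alpha,\beta)=\langle\nabla_i\alpha_j,\nabla_j\beta_i\rangle-\langle\nabla_i\alpha_i,\nabla_j\beta_j\rangle,\qquad V_i(\alpha)=\langle\alpha_j,\nabla_j\alpha_i\rangle-\langle\alpha_i,\nabla_j\alpha_j\rangle .$$
Then $\mathcal N(\phi,\phi)=|X|^2-|E|^2$. For functions $m,\tilde m$,
$$\mathcal N(m\alpha,\tilde m\alpha)=m\tilde m\,\mathcal N(\alpha,\alpha)+\nabla_i(m\tilde m)V_i(\alpha).\tag{2.2}$$
Integrating by parts and commuting derivatives gives the Bochner formula
$$\int_Y\mathcal N(m\phi,\phi)+m\big(\mathrm{Ric}(\phi,\phi)+2\langle B,C\rangle\big)=0.\tag{2.3}$$
A symmetric tensor $k$ is a $TY$-valued one-form, so the same formula with the connection $\omega$ gives
$$\int_Y\mathcal N(mk,k)+m\,\mathcal R(k)=0,\qquad\mathcal R(k)=\mathrm{Ric}(k,k)+2\langle\star F_\omega,\mathrm{cof}\,k\rangle.\tag{2.4}$$
This identity is bilinear in $mk$ and $k$, so it holds whenever both lie in $W^{1,2}$.

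The equations, followed by (2.3) with $m=1$, give
$$\frac{d}{dy}\int_Y\langle\phi,B\rangle=\int_Y|B|^2-\langle B,C\rangle+|E|^2=\int_Y|B|^2+\tfrac12\big(|E|^2+|X|^2+\mathrm{Ric}(\phi,\phi)\big).\tag{2.5}$$
This is the formula of [3], restricted to solutions. The large quantities $P$ and $C$ enter only through the Nahm combination $B=P+C$.

To find the boundary term, write $a=A-\omega$, so that $B=\star(F_\omega+d_\omega a+a\wedge a)$. We have $\langle e,\star F_\omega\rangle=-R/2$, and $\int_Y\langle e,\star d_\omega a\rangle=0$ because $d_\omega e=0$. Hence (1.2) implies
$$\int_Y\langle\phi,B\rangle=-\frac1{2y}\int_YR+o(1)\qquad(y\to0).\tag{2.6}$$

### 2.2 The Model Solutions

For $\rho\ge0$, let
$$f=\rho\coth\rho y,\qquad s=\rho/\sinh\rho y,$$
with $f=s=1/y$ if $\rho=0$. Then $f'=-s^2$, $s'=-fs$ and $f^2-s^2=\rho^2$. Given a unit vector $v$ and a rotation $U$, the matrix
$$\phi=US,\qquad S=s\,g+(f-s)\,v\otimes v\tag{2.7}$$
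is the familiar axially symmetric solution of Nahm's equations $\phi'+C=0$. With $\nu=\rho v$, it has $h=\nu\otimes\nu+s^2g$.

**Proposition 2.1.** *Every solution of Nahm's equations on $(0,\infty)$ that is unbounded as $y\to0$ has the form (2.7).*

We have $\Delta'=-|C|^2\le-3|\Delta|^{4/3}$. If $\Delta$ were negative somewhere, it would blow up at a finite $y$, so $\Delta\ge0$. If $\Delta$ vanished somewhere, then $C$ would vanish from there on and $\phi$ would be constant. Thus $\Delta>0$, and $|C|^2$ is integrable at infinity.

Since $h'=-2\Delta g$, the eigenvectors of $h$ are constant and its eigenvalues are $\lambda+\rho^2\ge\lambda+b^2\ge\lambda$, with $\rho,b$ constant. From $|C|^2\ge b^4$ we get $b=0$. Then $\lambda'=-2\lambda\sqrt{\lambda+\rho^2}$, and the solution unbounded at $0$ is $\lambda=s^2$. Finally, $\phi'=-\Delta\phi h^{-1}$ implies that $\phi h^{-1/2}$ is constant. $\square$

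We will use the scale-invariant quantities
$$r=y|\phi|,\qquad z=y^2|C|.$$
On a model solution, with $\sigma=\rho y$, we have $r^2=\sigma^2+3\sigma^2/\sinh^2\sigma$, and so
$$\sigma^2\le r^2\le\sigma^2+3,\qquad z\le c(1+r^2)e^{-r}.\tag{2.8}$$

### 2.3 A Formula Adapted To The Model Solutions

Adding (2.3) to the middle expression in (2.5) removes $\langle B,C\rangle$ at the price of $\mathrm{Ric}(\phi,\phi)$. We want to remove $\langle B,C\rangle$ near every model solution, but to pay only a small part of the price when $r$ is large. For large $r$ the model solutions are nearly of rank one. In that region the Ricci term can be cancelled by subtracting (2.4), with
$$k=h/|\phi|.$$
This is a Lipschitz function of $\phi$.

Set $K=10^4$. Let $\delta\in(0,1)$ and $T\ge3$ be constants, to be chosen shortly. Define the weights
$$\mu_1=\min\{1,(T/r)^{5/4}\},\qquad\mu=\min\big\{1,\ \mu_1\max\{1,(K/z)^\delta\}\big\},\qquad\mu_2=\mu-\mu_1\ge0 .$$
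We also fix $y_1\in(0,1]$, and *for $y<y_1$ we take instead $\mu=\mu_1=1$ and $\mu_2=0$*. The weights will never be differentiated in $y$. Notice that $\mu=1$ whenever $|C|\le\kappa$, where
$$\kappa=Ky^{-2}\min\{1,(T/r)^{5/(4\delta)}\}.$$

Where $\mu<1$, part of $\langle B,C\rangle$ survives. We compensate with the total derivative of
$$\Gamma=-\operatorname{sgn}(\Delta)\,(|\Delta|-\ell_+)_+,\qquad\ell=\frac{\kappa^2-|C|^2}{18|\phi|},$$
where $x_+=\max(x,0)$. This is a locally Lipschitz function of $(\phi,y)$. It vanishes near $\phi=0$, and it vanishes on any Nahm pole solution for small $y$. It equals $-\Delta$ when $|C|\ge\kappa$. By (2.1), it follows that $|\Gamma+\Delta|\le K^{3/2}y^{-3}$ everywhere.

Now define
$$\begin{aligned}\mathcal Q&=|B|^2-(1-\mu)\langle B,C\rangle+\frac{d\Gamma}{dy},\\ \mathcal G&=|E|^2+\tfrac12\mathcal N(\mu\phi,\phi)-\tfrac12\mathcal N(\mu_2k,k),\\ \mathcal W&=\tfrac12\mu\,\mathrm{Ric}(\phi,\phi)-\tfrac12\mu_2\mathcal R(k).\end{aligned}$$
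By (2.3), (2.4) and (2.5), the derivative of $\int_Y(\langle\phi,B\rangle+\Gamma)$ is $\int_Y(\mathcal Q+\mathcal G+\mathcal W)$. Integrating and using (2.6), we obtain
$$\int_0^1\!\!\int_Y\Big(\mathcal Q+\mathcal G+\mathcal W-\frac R{2y^2}\Big)=\mathrm{cs}(1)+\int_{Y\times\{1\}}\Big(\Gamma+\Delta+\frac R2\Big).\tag{2.9}$$
The last integral is bounded independently of the solution.

### 2.4 Positivity

**Proposition 2.2.** *If $\delta$ is chosen small enough and then $T$ large enough, the following hold, the first three almost everywhere.*

(a) $\mathcal Q\ge\frac1{16}\mu|B|^2$ *and* $|P|^2\le32\mathcal Q+2K^2y^{-4}$.

(b) $\mathcal G\ge\frac12|E|^2+\frac1{48}\mu_1|X|^2$.

(c) $|\mathcal W|\le c\mu_1|\phi|^2$.

(d) $\mu=1$ *in a neighborhood of each point $(\phi,y)$ of a model solution.*

Part (d) is clear where $r<T$. Where $r\ge T$, (2.8) gives $|C|<\kappa$ if $T$ is large.

For (a), suppose first that $|C|>\kappa$. Then $\Gamma=-\Delta$ nearby, so
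$$\mathcal Q=|P|^2+\mu\langle P,C\rangle+\mu|C|^2\ge\tfrac12|P|^2+\tfrac12\mu|C|^2,$$
which gives both claims.

Suppose next that $|C|\le\kappa$. Then $\mu=1$, and it suffices to show that $\mathcal Q\ge|B|^2/16$. Almost everywhere on the set $\Gamma=0$, we have $\mathcal Q=|B|^2$. On the remaining set, $0\le\ell<|\Delta|$ and $\Gamma=-\Delta\pm\ell$, so
$$\mathcal Q\ge|P|^2+\langle P,C\rangle+|C|^2-|\ell'|.$$
On this set, (2.1) gives $\ell\le|C||\phi|/3$ and
$$\kappa^2/18\le|C|^2/18+|\Delta||\phi|\le|C|^2.$$
Differentiating $\ell$, we find
$$|\ell'|\le\Big(\frac16+\frac13\Big)|C||P|+\frac{2|C|^2}{|\phi|}\frac{|\kappa'|}{\kappa}.$$
Since $|P|^2+|C|^2-\frac32|P||C|\ge\frac14(|P|^2+|C|^2)$, it remains to bound the last term by $\frac18(|P|^2+|C|^2)$.

If $r<T$, that term is $4|C|^2/r$. Here $r^2\ge z\ge K/\sqrt{18}$, so $r>32$, as required. If $r\ge T$, then $|\kappa'|/\kappa\le4\delta^{-1}(y^{-1}+|P|/|\phi|)$ and $|C|/|\phi|^2\le K/T^2$. The term is then at most
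$$8\delta^{-1}\big(T^{-1}|C|^2+KT^{-2}|C||P|\big),$$
which is small enough for large $T$. Thus $\mathcal Q\ge\frac18(|P|^2+|C|^2)\ge\frac1{16}|B|^2$, proving (a).

For (b), split $X$ into its symmetric and antisymmetric parts $X^s,X^a$, so that $|X^a|^2=\frac12|E|^2$. Put $J_i(X)=\langle\phi_j,X_{ij}\rangle/|\phi|$. Then
$$\nabla|\phi|=J(X^s)+J(X^a),\qquad V(\phi)=|\phi|\big(J(X^s)-J(X^a)\big).$$
A symmetric traceless $3\times3$ matrix $N$ satisfies $|N\xi|^2\le\frac23|N|^2$ for unit vectors $\xi$. This is the algebraic form of the refined Kato inequality (see [12]), and it implies $|J(X^s)|^2\le\frac23|X^s|^2$. Hence (2.2) gives
$$\mathcal N(\mu_1\phi,\phi)\ge\mu_1\Big(\big(1-\tfrac54\cdot\tfrac23\big)|X^s|^2-|X^a|^2\Big)\ge\mu_1\big(\tfrac16|X|^2-|E|^2\big).\tag{2.10}$$
This proves (b) almost everywhere on the set $\mu_2=0$, where (c) is obvious.

Where $\mu_2>0$, we have $r>T$ and $z<K$. Put $\varepsilon=|C|/|\phi|^2\le1$. Then
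$$\mu\varepsilon^2\le\mu_1(K/r^2)^\delta\varepsilon^{2-\delta}\le(K/T^2)^\delta\mu_1.\tag{2.11}$$
Let $q$ be the part of $X$ whose values are orthogonal to the direction of the largest singular value of $\phi$, and let $\varpi=|q|+\varepsilon|X|$. In Appendix A we verify that, with universal constants,
$$\begin{gathered}\mathcal N(\phi,\phi)-\mathcal N(k,k)\ge|q|^2-|E|^2-c\,\varepsilon|X|\varpi,\\ |V(\phi)-V(k)|\le c\,\varepsilon|\phi|\varpi,\qquad\big|\nabla|C|\big|\le c|\phi|\varpi .\end{gathered}\tag{2.12}$$
The definition of the weights then gives
$$|\nabla\mu_2|\le c\mu\Big(\frac{|X|}{|\phi|}+\frac{\delta\,\varpi}{\varepsilon|\phi|}\Big).$$
Combining this with (2.2), (2.10) and (2.12), we get
$$\begin{aligned}2\mathcal G&\ge|E|^2+\tfrac16\mu_1|X|^2+\mu_2|q|^2-c\mu\big(\delta\varpi^2+\varepsilon|X|\varpi\big)\\&\ge|E|^2+\tfrac1{12}\mu_1|X|^2+\tfrac1{12}\mu|q|^2-c_*\mu\big(\delta|q|^2+\delta^{-1}\varepsilon^2|X|^2\big),\end{aligned}$$
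with $c_*$ universal. Choose $\delta\le1/(12c_*)$, and then $T$ so that $c_*\delta^{-1}(K/T^2)^\delta\le1/24$. Now (2.11) gives (b).

Finally, Appendix A shows that $\mathcal R(k)=\mathrm{Ric}(\phi,\phi)+O(\varepsilon^2|\phi|^2)$, so (2.11) also gives (c). $\square$

We fix $\delta$ and $T$ from now on. The proof of (b) was purely algebraic. Thus, wherever the weights are smooth in $\phi$, $\mathcal G$ is a positive quadratic form on all trace-free tensors $X$.

## 3 Weak $\mathbb Z/2$ Harmonic One-Forms

### 3.1 Overview

The limits constructed in section 5 are not known in advance to be continuous. We therefore work with the following class, and use no regularity theory for the zero set.

**Definition 3.1.** *A weak $\mathbb Z/2$ harmonic one-form is an $L^2$ one-form $\nu$, defined up to sign, such that $\Sigma=|\nu|^{-3/2}\nu\otimes\nu$ lies in $W^{1,2}$, and $\nabla\nu$ is symmetric and traceless almost everywhere on $\{\nu\ne0\}$.*

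Here $\nabla\nu$ is defined from $\nabla\Sigma$ by the chain rule. All expressions in $\nu$ are taken to vanish where $\nu=0$. We write $\nu=\rho v$ with $|v|=1$. Since $|\nabla\Sigma|^2$ is comparable to $|\nabla\nu|^2/\rho$, the integral $\Theta(\nu)$ is finite. Our aim in this section is to determine its sign.

### 3.2 Bochner Formulas

For a unit vector field, $\mathcal N(v\otimes v,v\otimes v)=\mathcal N(v,v)$ and $V(v\otimes v)=V(v)$. So (2.2) gives $\mathcal N(m\Sigma,\Sigma)=\mathcal N(p\nu,\nu)$, where $m=\rho\,p(\rho)$. Harmonicity gives $\mathcal N(\nu,\nu)=|\nabla\nu|^2$ and $V(\nu)=\rho\nabla\rho$. Applying (2.4) to $\Sigma$, we find
$$\int_Yp\big(|\nabla\nu|^2+\mathrm{Ric}(\nu,\nu)\big)+\rho\frac{dp}{d\rho}|\nabla\rho|^2=0$$
whenever $m\Sigma\in W^{1,2}$. The choice $p=1/\rho$ yields
$$\int_Y\frac{|\nabla\nu|^2-|\nabla\rho|^2}{\rho}+\rho\,\mathrm{Ric}(v,v)=0.\tag{3.1}$$
The choice $p=\min(1,N/\rho)$ yields $\int_{\rho<N}|\nabla\nu|^2\le c\int_Y\rho^2$. Hence $\nabla\nu\in L^2$, and letting $N\to\infty$ gives
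$$\int_Y|\nabla\nu|^2+\mathrm{Ric}(\nu,\nu)=0.\tag{3.2}$$

Let $\mathrm{Ric}_0$ be the traceless Ricci tensor. Adding $\frac32$ times (3.1) to the definition of $\Theta$, we get
$$\Theta(\nu)=\int_Y\mathcal D+\tfrac32\rho\,\mathrm{Ric}_0(v,v),\qquad\mathcal D=\frac{|\nabla\nu|^2-\frac32|\nabla\rho|^2}{\rho}.\tag{3.3}$$
Write $N=\nabla\nu$ in a frame whose first vector is $v$. Since $\nabla\rho=Nv$,
$$\rho\mathcal D=\tfrac12(N_{12}^2+N_{13}^2)+\tfrac12(N_{22}-N_{33})^2+2N_{23}^2.$$
Thus $\rho\mathcal D$ is comparable to the squared distance from $\nabla\nu$ to the line spanned by $3v\otimes v-g$.

### 3.3 The Vanishing Theorem

By a hyperbolic metric we mean one of any constant negative curvature.

**Proposition 3.2.** *A hyperbolic metric on $Y$ has a $C^2$ neighborhood in which every nonzero weak $\mathbb Z/2$ harmonic one-form has $\Theta(\nu)>0$.*

Consider first the hyperbolic metric itself. If $\Theta(\nu)\le0$, then $\mathcal D=0$ by (3.3). So, for some function $\lambda$, almost everywhere on $\{\rho>0\}$,
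$$\nabla\rho=\lambda v,\qquad\rho\nabla v=-\tfrac12\lambda\,(g-v\otimes v).\tag{3.4}$$
Let $\xi$ denote a unit tangent vector. By (3.4), the function $(1-\langle v,\xi\rangle^2)/\rho$ has zero derivative along the geodesic flow where $\rho>0$. It is the analog of Clairaut's integral. On the unit tangent bundle, set
$$\Phi=\Big(1-\frac{1-\langle v,\xi\rangle^2}{\rho}\Big)_+,$$
with $\Phi=0$ where $\rho=0$.

We claim that $\Phi$ is invariant under the flow. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $\chi(\rho/\eta)\Phi$ is a Lipschitz function of $(\Sigma,\xi)$, so it lies in $W^{1,2}$. Its derivative along the flow is supported in $\{\eta\le\rho\le2\eta\}$ and bounded by $c\eta^{-1}|\nabla\rho|\Phi$. On each unit sphere, $\Phi$ is supported in a set of area at most $c\rho$. The $L^1$ norm of the derivative is therefore at most
$$c\int_{0<\rho\le2\eta}|\nabla\rho|,$$
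which tends to zero with $\eta$. This proves the claim.

The geodesic flow of a closed connected hyperbolic manifold is ergodic [13], so $\Phi$ is constant almost everywhere. But on any unit sphere where $\rho>0$, $\Phi$ is continuous and nonconstant. Hence $\nu=0$.

Now let $g_n$ converge in $C^2$ to the hyperbolic metric. Suppose that $\nu_n$ is weakly harmonic for $g_n$, with $\Theta(\nu_n)\le0$ and $\int\rho_n=1$. By (3.1) and $|\nabla\rho_n|^2\le\frac23|\nabla\nu_n|^2$, the tensors $\Sigma_n$ are bounded in $W^{1,2}$. A subsequence converges weakly in $W^{1,2}$, strongly in $L^4$ and almost everywhere to some $\Sigma=\rho^{1/2}v\otimes v\not\equiv0$.

Condition (3.4) says that $\nabla\Sigma$ lies in a line that depends continuously on $v\otimes v$ and the metric. Let $\Pi$ be the projection orthogonal to that line. By (3.3),
$$\int_Y|\Pi_n\nabla\Sigma_n|^2\le c\int_Y\mathcal D_n\to0.$$
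On $\{\rho>0\}$, the $\Pi_n$ converge boundedly almost everywhere to $\Pi$, so $\Pi\nabla\Sigma=0$ there. The limit therefore satisfies (3.4), which we have just shown to be impossible. $\square$

## 4 The Moduli Space On A Hyperbolic Three-Manifold

Here we state the asymptotic result, whose proof is postponed to section 5, and draw its consequences. As before, $\|\cdot\|$ is the $L^2$ norm on $Y$.

**Theorem 4.1.** *For any metric on $Y$, Nahm pole solutions on $Y\times(0,1]$ have the following properties.*

(i) $\mathrm{cs}(1)\ge-c(1+\|\phi(1)\|)$.

(ii) *Upper bounds for $\mathrm{cs}(1)$ and $\|\phi(1)\|$ imply bounds for $\int_0^1\!\int_Y(|B|^2+|E|^2)$ and $\sup_{1/2\le y\le1}\|\phi(y)\|$.*

(iii) *Suppose that $\Lambda_n=\|\phi_n(1)\|\to\infty$ and that $\mathrm{cs}_n(1)/\Lambda_n$ is bounded above. Then there is a weak $\mathbb Z/2$ harmonic one-form $\nu$ with $\|\nu\|=1$ such that, along a subsequence,*
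$$\Lambda_n^{-2}h_n(1)\to\nu\otimes\nu\ \text{ in }L^1,\qquad\liminf\mathrm{cs}_n(1)/\Lambda_n\ge\Theta(\nu).$$

As a check, let $Y$ be the product of a circle with a surface, and let $\nu$ be the real part of the square root of a holomorphic quadratic differential. Then $|\nabla\nu|^2=2|\nabla\rho|^2$ and $\mathrm{Ric}(v,v)=R/2$, so (3.1) gives exactly $\Theta(\nu)=0$. This is consistent with the noncompact family in [7].

### 4.1 The A Priori Bound

For the rest of this section, the metric is hyperbolic, or more generally lies in the neighborhood given by Proposition 3.2.

**Theorem 4.2.** *There are $c_1,c_2>0$ such that $\mathrm{cs}(1)\ge c_1\|\phi(1)\|-c_2$ for every Nahm pole solution on $Y\times(0,1]$.*

Otherwise there are solutions with $\mathrm{cs}_n(1)<\|\phi_n(1)\|/n-n$. By Theorem 4.1(i), $\|\phi_n(1)\|\to\infty$. Part (iii) then produces $\nu\ne0$ with $\Theta(\nu)\le0$, contradicting Proposition 3.2. $\square$

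By rescaling the metric, the same bound holds at any $y_0>0$, with constants depending on $y_0$.

### 4.2 Compactness

We use the first case of Theorem A of Taubes [6]. It concerns a sequence of Nahm pole solutions on $Y\times(0,\infty)$ for which $\sup_y\mathrm{cs}_n(y)$ and $\|\phi_n(1)\|$ are bounded above. It states that, after gauge transformations, a subsequence converges to a Nahm pole solution. The convergence is $C^\infty$ on compact sets, and the differences from the limit tend to zero in $W^{1,2}(Y\times(0,1])$. The appendix of [6] identifies the boundary condition used there with that of [3].

Theorem 4.2 makes the hypothesis on $\|\phi_n(1)\|$ automatic, and we obtain the following.

**Theorem 4.3.** *For every $c_0$, the space of gauge equivalence classes of Nahm pole solutions on $Y\times(0,\infty)$ with $\mathrm{cs}\le c_0$ is sequentially compact for this convergence.*

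As usual on a cylinder, this notion of convergence allows energy to move off to $y=\infty$. The next result controls the instanton number in spite of that.

### 4.3 The Instanton Number

Up to normalization, the instanton number of a solution is $\int_0^\infty\!\int_Y\langle E,B\rangle$.

**Theorem 4.4.** *Consider the Nahm pole solutions for which $A+i\phi$ converges smoothly to a flat connection as $y\to\infty$. They satisfy a common upper bound on $\mathrm{cs}$, and their instanton numbers form a finite set.*

For a complex connection $\omega+\zeta$, define, using the complex bilinear pairing,
$$\mathrm{CS}(\omega+\zeta)=\int_Y\langle\zeta,\star F_\omega\rangle+\tfrac12\langle\zeta,\star d_\omega\zeta\rangle+\det\zeta .$$
Expanding about $A$ and using (1.1), we find
$$\mathrm{CS}(A+i\phi)=\mathrm{CS}(A)-\tfrac12\int_Y\langle\phi,E\rangle+i\,\mathrm{cs},\qquad\frac d{dy}\mathrm{CS}(A+i\phi)=i\int_Y|E|^2+|P|^2 .$$
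Also $\mathrm{CS}(A(y))=\int_0^y\!\int_Y\langle E,B\rangle$. So $\operatorname{Re}\mathrm{CS}(A+i\phi)$ is independent of $y$ and equals the instanton number.

Gauge transformations change $\mathrm{CS}$ by elements of a discrete subgroup of $\mathbb R$. Modulo this subgroup, $\mathrm{CS}$ is constant on each of the finitely many components of the representation variety of $\pi_1(Y)$. Hence $\mathrm{cs}(\infty)$ takes finitely many values, and the instanton numbers lie in finitely many cosets of a discrete group.

Theorem 4.2 now bounds $\|\phi(1)\|$. Averaging $\operatorname{Re}\mathrm{CS}$ over $1/2\le y\le1$ and applying Theorem 4.1(ii) shows that the instanton number is bounded. It therefore takes finitely many values. $\square$

## 5 Analytic Theory

We now prove Theorem 4.1, for an arbitrary metric. We first show that the terms in (2.9) are of linear size. We then rescale $y$, identify the limit as a family of model solutions, and estimate (2.9) on that family.

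### 5.1 The Energy Bound

Let $\Lambda\ge\max(\Lambda_0,\|\phi(1)\|)$, where $\Lambda_0$ is a large constant. Take $y_1=1/\Lambda$, and set
$$\mathcal E=\int_0^1\!\!\int_Y(\mathcal Q+\mathcal G),\qquad L=\Lambda+\sqrt{\mathcal E}.$$
The integral is finite by (1.2).

**Proposition 5.1.** *If $\Lambda_0$ is large enough, then*
$$\|\phi(y)-\phi(1)\|\le c\big(y^{-1}+\sqrt{\mathcal E}\big)\qquad(0<y\le1),\tag{5.1}$$
$$\int_Y|\mathcal W|\le c\,y^{-5/4}L^{3/4}\qquad(y_1\le y\le1),\tag{5.2}$$
$$\int_Y|h-y^{-2}g|\le c\big(L^2+\sqrt{\mathcal E/y}\big)\qquad(0<y\le y_1),\tag{5.3}$$
$$\mathcal E\le2\,\mathrm{cs}(1)+c\Lambda.\tag{5.4}$$

By Proposition 2.2(a), the integral of $\|P\|$ over $[t,2t]\cap(0,1]$ is at most $c(\sqrt{t\mathcal E}+1/t)$. Summing over $t=y,2y,4y,\dots$ gives (5.1). In particular,
$$\|\phi(y)\|\le c(y^{-1}+L).$$
Proposition 2.2(c) gives $|\mathcal W|\le cy^{-5/4}|\phi|^{3/4}$ for $y\ge y_1$, so (5.2) follows by Hölder's inequality.

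For (5.3), we work on each line $\{x\}\times(0,y_1]$. Put $\beta(x)=\int_0^{y_1}|B|^2dy$, so that $\int_Y\beta\le16\mathcal E$.

First we bound $w=\Delta-y^{-3}$ from above. Let $\gamma=\sqrt3\,y^{-2}$. Where $w>0$, (2.1) and convexity give $|C|^2-\gamma^2\ge4w/y$. There we also have
$$|B|(|C|-\gamma)\le|B|^2+\tfrac14(|C|^2-\gamma^2),$$
and therefore
$$w'=\langle B,C\rangle-(|C|^2-\gamma^2)\le\gamma|B|+|B|^2-3w/y .$$
Since $y^3w\to0$ as $y\to0$, integration gives
$$w_+\le y^{-3/2}\sqrt\beta+\beta.\tag{5.5}$$

Next we use the identity
$$(h_{ij}-y^{-2}g_{ij})'=\langle\phi_i,B_j\rangle+\langle B_i,\phi_j\rangle-2w\,g_{ij}.$$
Integrate it from $y$ to $y_1$. The norm of the traceless part of $h(y)$ and the positive part of $|\phi(y)|^2-3y^{-2}$ are then both at most
$$c|\phi(y_1)|^2+c\int_y^{y_1}\big(|\phi||B|+w_+\big).$$
By (5.5), the bound on $\|\phi\|$ and the Cauchy-Schwarz inequality, the integral of this over $Y$ is at most $c(L^2+\sqrt{\mathcal E/y})$.

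It remains to bound $|\phi|$ from below. We have $|\phi|'\ge-|B|-|\phi|^2/\sqrt3$. So $\sqrt3/y-|\phi|$ has derivative at most $|B|$ where it is positive, and it tends to zero at $y=0$. Hence it is at most $\sqrt{y\beta}$, and
$$3y^{-2}-|\phi|^2\le2\sqrt{3\beta/y}.$$
This completes the proof of (5.3).

For $y<y_1$, we have $\mathcal W-R/2y^2=\frac12\langle\mathrm{Ric},h-y^{-2}g\rangle$. Inserting (5.2) and (5.3) in (2.9) therefore gives
$$\mathcal E\le\mathrm{cs}(1)+cL^2/\Lambda\le\mathrm{cs}(1)+2c(\Lambda+\mathcal E/\Lambda).$$
For large $\Lambda_0$, this is (5.4). $\square$

Since $\mathcal E\ge0$, Theorem 4.1(i) follows from (5.4). Under the hypotheses of (ii), the proposition bounds $\int_0^1\!\int_Y|h-y^{-2}g|$, as well as $\|\phi(y)\|$ for $y\ge1/2$. Applying (2.9) again, now with $y_1=1$, bounds the integral of $|B|^2+|E|^2$. This proves (ii).

### 5.2 The Rescaled Limit

Take a sequence as in (iii), and apply Proposition 5.1 with $\Lambda=\Lambda_n$. Then $\mathcal E_n\le c\Lambda_n$, where constants may now depend on the assumed bound for $\mathrm{cs}_n(1)/\Lambda_n$. Use the coordinate $\tau=\Lambda_ny$ and set
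$$\tilde\phi_n=\phi_n/\Lambda_n,\quad\tilde a_n=A_n-\omega,\quad\tilde X_n=X_n/\Lambda_n,\quad\tilde E_n=E_n/\Lambda_n,\quad\tilde B_n=B_n/\Lambda_n^2.$$
From here on a prime denotes $\partial_\tau$. Thus
$$\tilde a_n'=\tilde E_n,\qquad\tilde a_n(0)=0,\qquad\tilde\phi_n'+\mathrm{cof}\,\tilde\phi_n=\tilde B_n.$$
The weights are scale-invariant, and $y_1$ becomes $\tau=1$. We write $\tilde{\mathcal G}_n=\Lambda_n^{-2}\mathcal G_n$ and $\tilde{\mathcal W}_n=\Lambda_n^{-2}\mathcal W_n$. Proposition 2.2 gives
$$\int_0^{\Lambda_n}\!\!\int_Y\Lambda_n^2\mu_1|\tilde B_n|^2+|\tilde E_n|^2+\mu_1|\tilde X_n|^2\le c.\tag{5.6}$$

Fix $I=[\tau_0,\tau_1]$ with $0<\tau_0<1<\tau_1$. In (2.9), discard $\mathcal Q$, discard $\mathcal G$ outside $I$, and estimate the remaining terms outside $I$ by (5.2) and (5.3). The result is
$$\frac{\mathrm{cs}_n(1)}{\Lambda_n}\ge\int_I\!\int_Y\Big(\tilde{\mathcal G}_n+\tilde{\mathcal W}_n-\frac R{2\tau^2}\Big)-c\big(\tau_0^{1/2}+\tau_1^{-1/4}+\Lambda_n^{-1}\big).\tag{5.7}$$

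We now extract a limit on $Y\times I$, with bounds that may depend on $I$. The fields $\tilde\phi_n$ and $\tilde a_n$ are bounded in $L^2$ on each slice. By Proposition 2.2(a), $\tilde\phi_n'$ is bounded in $L^2$. Since $\mu_1^{-1}\le c(1+|\tilde\phi_n|)^{5/4}$, (5.6) shows that $\tilde X_n$ is bounded in $L^{16/13}$ and that $\tilde B_n\to0$ in that space. Hence $\nabla^\omega\tilde\phi_n=\tilde X_n-[\tilde a_n,\tilde\phi_n]$ is bounded in $L^1$. By Rellich's theorem, a subsequence of $\tilde\phi_n$ converges almost everywhere.

The convergence is strong in $L^2$. Indeed, (5.6) bounds $\psi_n=(1+|\tilde\phi_n|)^{3/8}$ in $L^2(I;W^{1,2}(Y))$, and hence in $L^2(I;L^6(Y))$. On each slice,
$$\int_{|\tilde\phi_n|>N}|\tilde\phi_n|^2\le\min\big\{c,\ N^{-1/4}\|\psi_n\|_{L^6}^6\big\}\le cN^{-1/12}\|\psi_n\|_{L^6}^2.$$
So $|\tilde\phi_n|^2$ is uniformly integrable on $Y\times I$.

Pass to a diagonal subsequence as $I$ exhausts $(0,\infty)$. From now on, $\phi$ denotes the strong limit, and $a,E,X$ denote the weak limits. They satisfy
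$$X=\nabla^\omega\phi+[a,\phi],\qquad X_{ii}=0,\qquad a_i'=E_i=\epsilon_{ijl}X_{jl},\qquad\phi'+\mathrm{cof}\,\phi=0.$$
By (5.3), $\int_Y|h-\tau^{-2}g|\le c$ for almost every $\tau<1$. Fatou's lemma shows that $\phi(x,\tau)$ is unbounded as $\tau\to0$ for almost every $x$. By Proposition 2.1, $\phi(x,\cdot)$ is a model solution, with parameters $U(x)$ and $\nu(x)=\rho v$.

By (5.1),
$$\|\tilde\phi_n(\tau)-\phi_n(1)/\Lambda_n\|\le c(\tau^{-1}+\Lambda_n^{-1/2}).$$
Also $h=\nu\otimes\nu+s^2g$, with $s\le1/\tau$. Letting $n\to\infty$ and then $\tau\to\infty$, we conclude that $\Lambda_n^{-2}h_n(1)\to\nu\otimes\nu$ in $L^1$. In particular $\|\nu\|=1$.

We can now pass to the limit in (5.7). The $\mathcal W$ term converges, because $\mathcal W$ is continuous in $\phi$ and at most quadratic. For the $\mathcal G$ term, note that $r$ is a nonconstant analytic function of $\tau$ if $\rho>0$, and equals $\sqrt3$ if $\rho=0$. So $r\ne T$ almost everywhere. Together with Proposition 2.2(d), this shows that the weights are smooth near the limiting value of $\phi$ at almost every point.

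The coefficients of the positive quadratic forms $\tilde{\mathcal G}_n$ thus converge almost everywhere. By Egorov's theorem, they are bounded and converge uniformly off sets of arbitrarily small measure. Weak lower semicontinuity applies on the complements of these sets. Finally, letting $\tau_0\to0$ and $\tau_1\to\infty$, we obtain
$$\liminf\frac{\mathrm{cs}_n(1)}{\Lambda_n}\ge\mathcal I:=\int_0^\infty\!\!\int_Y\Big(\mathcal G+\mathcal W-\frac R{2\tau^2}\Big),\qquad\int_0^\infty\!\!\int_Y|E|^2+\mu_1|X|^2<\infty.\tag{5.8}$$

### 5.3 The Limiting One-Form

We next show that $\nu$ satisfies Definition 3.1. For almost every $\tau$, $\phi(\cdot,\tau)$ lies in $W^{1,1}(Y)$. Its weak derivative agrees almost everywhere with its approximate derivative [14]. On $\{\rho>0\}$, the quantities $U$, $\rho$ and $v\otimes v$ are smooth functions of $\phi$ on any one such slice. We may therefore differentiate (2.7) at almost every point of this set.

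We get $X_i=U(\nabla_iS+b_iS)$, where $b_i=U^{-1}\nabla_iU+U^{-1}(\mathrm{ad}\,a_i)U$ is skew-symmetric. Choose a frame of $TY$ with first vector $v$, and use its image under $U$ in the adjoint bundle. Write $X_{ijl}$ for the $l$-th component of $X_{ij}$. For $\alpha=2,3$, put
$$\theta_{i\alpha}=\nabla_iv_\alpha,\qquad u_{i\alpha}=\theta_{i\alpha}-(b_i)_{1\alpha}.$$
Then, with no sum on $\alpha$,
$$\begin{aligned}X_{i11}&=\partial_\rho f\,\nabla_i\rho,&X_{i\alpha\alpha}&=\partial_\rho s\,\nabla_i\rho,\\X_{i\alpha1}&=f\theta_{i\alpha}-su_{i\alpha},&X_{i1\alpha}&=fu_{i\alpha}-s\theta_{i\alpha}.\end{aligned}\tag{5.9}$$
Since $U$ and $v$ do not depend on $\tau$, we have $\sum(u_{i\alpha}')^2\le|E|^2$. Also $|\nabla\nu|^2=|\nabla\rho|^2+\rho^2\sum\theta_{i\alpha}^2$.

On almost every line, $E$ is square-integrable in $\tau$. Thus $u=O(\sqrt\tau)$ as $\tau\to\infty$, while $s$ decays exponentially. By (5.9), $X_{ij1}\to\nabla_i\nu_j$. The trace of $X_{ij1}$ vanishes, and its antisymmetric part is square-integrable in $\tau$. Therefore $\nabla\nu$ is symmetric and traceless.

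Again write $\sigma=\rho\tau$. Minimizing over $u$ gives
$$(f\theta-su)^2+(fu-s\theta)^2\ge\frac{\rho^2\theta^2}{1+2/\sinh^2\sigma}.$$
Moreover $\partial_\rho f=\coth\sigma-\sigma/\sinh^2\sigma>0$. Hence
$$|X|^2\ge\vartheta(\rho\tau)|\nabla\nu|^2,\tag{5.10}$$
where $\vartheta$ is positive and continuous on $(0,\infty)$, with $\vartheta(\sigma)\ge1-ce^{-\sigma}$.

For $1\le\rho\tau\le2$, (2.8) gives $r<T$, so $\mu_1=1$. Integrating (5.10) over this range and using (5.8), we find
$$\int_Y|\nabla\nu|^2/\rho<\infty.\tag{5.11}$$

Finally, choose Lipschitz functions $\chi_j(\rho)\to\rho^{1/2}$, compactly supported in $(0,\infty)$, with $|d\chi_j/d\rho|+|\chi_j|/\rho\le c\rho^{-1/2}$. Each $\chi_j(\rho)\,v\otimes v$ is a Lipschitz function of $\phi$ on a fixed slice, so it lies in $W^{1,1}$. By (5.11), these tensors are bounded in $W^{1,2}$. Their limit $\Sigma$ lies in $W^{1,2}$, so $\nu$ is a weak $\mathbb Z/2$ harmonic one-form. By section 3.2, $\nabla\nu\in L^2$ and (3.2) holds.

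### 5.4 Evaluation Of The Limit

It remains to show that $\mathcal I\ge\Theta(\nu)$. Since $\mu=1$ near the model solutions,
$$\mathcal G+\mathcal W=\tfrac12\big(|E|^2+|X|^2+\mathrm{Ric}(\phi,\phi)\big)-\tfrac12\big(\mathcal N(\mu_2k,k)+\mu_2\mathcal R(k)\big).$$
On almost every slice, $k\in W^{1,1}$. The formula $k=(\nu\otimes\nu+s^2g)/\sqrt{\rho^2+3s^2}$ shows that $|\nabla k|\le c|\nabla\nu|$, so $k\in W^{1,2}$. Since $|\phi|=\operatorname{tr}k$, the tensor $\mu_2k=(1-\mu_1)k$ is a Lipschitz function of $k$, and it too lies in $W^{1,2}$. By (2.4), the last bracket integrates to zero over $Y$.

Next, $\mathrm{Ric}(\phi,\phi)=\mathrm{Ric}(\nu,\nu)+Rs^2$. Using (3.2) on each slice, we get
$$\mathcal I=\frac12\int_0^\infty\!\!\int_Y\Big(|E|^2+|X|^2-|\nabla\nu|^2+R\,(s^2-\tau^{-2})\Big).\tag{5.12}$$
The function $s^2-\tau^{-2}$ is nonpositive, and
$$\int_0^\infty(s^2-\tau^{-2})\,d\tau=\big[\tau^{-1}-f\big]_0^\infty=-\rho.\tag{5.13}$$
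By (5.10), the negative part of the remaining terms is at most $ce^{-\rho\tau}|\nabla\nu|^2$, which is integrable by (5.11). We may therefore do the $\tau$ integral first. The set $\rho=0$ contributes nonnegatively, so fix a line with $\rho>0$.

Put
$$H=(\rho\,\partial_\rho f)^2+2(\rho\,\partial_\rho s)^2=(f-\tau s^2)^2+2s^2(1-\tau f)^2.$$
The equations $f'=-s^2$ and $s'=-fs$ give
$$H=\big[(\tau f-1)(f-\tau s^2)\big]'.$$
The bracket vanishes at $\tau=0$ and equals $\rho^2\tau-\rho+o(1)$ at infinity. Hence
$$\int_0^\infty(H-\rho^2)\,d\tau=-\rho.\tag{5.14}$$
The first row of (5.9) contributes $H|\nabla\rho|^2/\rho^2$ to $|X|^2$.

For the second row, fix $i$ and $\alpha$. The function $u_*=\tau s\,\theta$ satisfies $u_*''=(f^2+s^2)u_*-2fs\,\theta$. Writing $u=u_*+\eta$, we find
$$(u')^2+(f\theta-su)^2+(fu-s\theta)^2=H\theta^2+2(u_*'\eta)'+(\eta')^2+(f^2+s^2)\eta^2.$$
Here $u_*'=s(1-\tau f)\theta$ vanishes at $\tau=0$ and decays exponentially at infinity. Since $u'\in L^2$, the function $\eta$ is bounded near $0$ and is $O(\sqrt\tau)$ at infinity. So the total derivative integrates to zero.

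Adding the two rows and using (5.14), we obtain
$$\int_0^\infty\big(|E|^2+|X|^2-|\nabla\nu|^2\big)\,d\tau\ \ge\ -\frac{|\nabla\nu|^2}{\rho}.$$
With (5.12) and (5.13), this gives $\mathcal I\ge\Theta(\nu)$, and completes the proof of Theorem 4.1. $\square$

## A Some Linear Algebra

Here we verify (2.12) and the estimate for $\mathcal R(k)$. Choose orthonormal frames in which $\phi$ is diagonal, with entries $s_1\ge s_2\ge s_3\ge0$. Orientations play no role. By homogeneity we may take $s_1=1$. Then $s_2\le3\varepsilon$ and $|\phi|=1+O(\varepsilon^2)$. Write $n_{ij}=X_{ij1}$. The components $X_{ij\alpha}$, $\alpha=2,3$, make up $q$. All sums in this appendix are written explicitly.

Differentiating $k=h/|\phi|$ gives
$$\nabla_ik_{jl}=\frac{s_lX_{ijl}+s_jX_{ilj}}{|\phi|}-\frac{\delta_{jl}s_j^2}{|\phi|^3}\sum_ms_mX_{imm}.$$
Up to errors $O(\varepsilon\varpi)$, this says that $\nabla_ik_{j1}=\nabla_ik_{1j}=n_{ij}$ and that the other components vanish. Insert these values in $\mathcal N(k,k)$. The terms with last index $1$ give $\sum n_{ij}n_{ji}$, since $n$ is traceless. Those with last index $\alpha$ give $n_{1\alpha}^2-n_{1\alpha}^2=0$. Therefore
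$$\mathcal N(\phi,\phi)-\mathcal N(k,k)=\sum_{i,j,\alpha}X_{ij\alpha}X_{ji\alpha}+O(\varepsilon|X|\varpi).$$
The sum is at least $|q|^2-|E|^2$. This is the first estimate in (2.12).

Next, using $V(k)=|\phi|^{-2}V(h)$, we have
$$V_i(\phi)=\sum_{j\ne i}(s_jX_{jij}-s_iX_{jji}),\qquad V_i(k)=\sum_{j\ne i}\frac{s_j^2-s_i^2}{|\phi|^2}(s_jX_{jij}+s_iX_{jji}).$$
In the difference, a component of $X$ with last index $l$ has coefficient
$$\pm s_l\Big(1-\frac{s_l^2-s_m^2}{|\phi|^2}\Big),\qquad m\ne l.$$
This is $O(\varepsilon^2)$ if $l=1$, and $O(\varepsilon)$ otherwise. The second estimate follows.

For the third, we have
$$|C|\,\nabla_i|C|=\sum_js_j(|\phi|^2-s_j^2)X_{ijj}=O(\varepsilon\varpi),$$
while $|C|=\varepsilon|\phi|^2$.

Finally, $k$ has eigenvalues $s_j^2/|\phi|$, so both $k^2-h$ and $\mathrm{cof}\,k$ are $O(\varepsilon^2)$. Restoring the scale, $\mathcal R(k)=\mathrm{Ric}(\phi,\phi)+O(\varepsilon^2|\phi|^2)$.

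## References

[1] A. Kapustin and E. Witten, *Electric-magnetic duality and the geometric Langlands program*, Commun. Number Theory Phys. **1** (2007) 1–236.

[2] E. Witten, *Fivebranes and knots*, Quantum Topol. **3** (2012) 1–137.

[3] R. Mazzeo and E. Witten, *The Nahm pole boundary condition*, arXiv:1311.3167.

[4] S. He, *The expansions of the Nahm pole solutions to the Kapustin-Witten equations*, arXiv:1808.03886.

[5] N. C. Leung and R. Takahashi, *Energy bound for Kapustin-Witten solutions on $S^3\times\mathbb R^+$*, arXiv:1801.04412.

[6] C. H. Taubes, *Sequences of Nahm pole solutions to the SU(2) Kapustin-Witten equations*, arXiv:1805.02773.

[7] S. He and R. Mazzeo, *Classification of Nahm pole solutions of the Kapustin-Witten equations on $S^1\times\Sigma\times\mathbb R^+$*, arXiv:1901.00274.

[8] S. He, R. Wentworth and B. Zhang, *$\mathbb Z/2$ harmonic 1-forms, $\mathbb R$-trees, and the Morgan-Shalen compactification*, arXiv:2409.04956.

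[9] D. Stern, *Scalar curvature and harmonic maps to $S^1$*, arXiv:1908.09754.

[10] V. Mikhaylov, *Teichmüller TQFT vs Chern-Simons theory*, arXiv:1710.04354.

[11] S. H. Esfahani and Y. Li, *Fueter sections and $\mathbb Z_2$-harmonic 1-forms*, arXiv:2410.06367.

[12] D. Calderbank, P. Gauduchon and M. Herzlich, *Refined Kato inequalities and conformal weights in Riemannian geometry*, J. Funct. Anal. **173** (2000) 214–255.

[13] E. Hopf, *Statistik der geodätischen Linien in Mannigfaltigkeiten negativer Krümmung*, Ber. Verh. Sächs. Akad. Wiss. Leipzig **91** (1939) 261–304.

[14] L. C. Evans and R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992, section 6.1.
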